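# The Bishop–Jones theorem and the Lyapunov dimension formula for $\mathrm{SL}_d(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any Zariski dense discrete subgroup of $\mathrm{SL}_d(\mathbb R)$. We prove that, in every flag variety, the Hausdorff dimension of the conical limit set of $\Gamma$ equals its affinity exponent. In particular, this computes the dimension of the limit set of every Zariski dense Anosov subgroup. The main step concerns finitely supported Zariski dense random walks. We compute the Furstenberg entropy of the stationary measure on every flag variety, and show that the dimension of this measure equals its Lyapunov dimension.

## 1. Introduction

Bishop and Jones [BJ] proved that the Hausdorff dimension of the conical limit set of a non-elementary Kleinian group equals its critical exponent. Skenderi [S1, S2] extended the construction behind their proof to higher rank, obtaining free semigroups of nearly full exponent but no dimension formula. The obstacle is that higher rank groups do not act conformally, so a large free semigroup need not obviously have a large limit set. We prove the dimension formula for $G=\mathrm{SL}_d(\mathbb R)$, $d\ge2$.

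### 1.1. Results

Let $\kappa(g)\in\mathbb R^d$ list the logarithms of the singular values of $g$ in decreasing order. Let $\Phi=\{(i,j):d\ge i>j\ge1\}$. We regard a *root* $\alpha=(i,j)\in\Phi$ as a matrix position, as the interval $[j,i]$, and as the linear form $a\mapsto a_j-a_i$.

Let $\mathcal F$ be the variety of full flags and $x_0$ the standard flag. For nonempty $\theta\subset\{1,\dots,d-1\}$, let $\mathcal F_\theta$ be the variety of flags with dimensions in $\theta$, equipped with a Riemannian metric. Its dimension is the size of
$$\Phi_\theta=\{(i,j): j\le k<i\text{ for some }k\in\theta\}.$$
For $0\le s\le|\Phi_\theta|$ put
$$\psi_s(a)=\min\Big\{\sum_{\alpha\in\Phi_\theta}t_\alpha\,\alpha(a):\ 0\le t_\alpha\le1,\ \sum t_\alpha=s\Big\}.$$
The *affinity exponent* of an infinite discrete group $\Gamma<G$ is
$$s_\theta(\Gamma)=\sup\Big\{s\le|\Phi_\theta|:\ \sum_{\gamma\in\Gamma}e^{-\psi_s(\kappa(\gamma))}=\infty\Big\}.$$

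The *shadow*
$$\mathcal O_R(\gamma)=\{kx_0:\ k\in \mathrm{SO}(d),\ \|e^{-\kappa(\gamma)}k^{-1}\gamma\|\le R\}$$
consists of the Weyl chambers at the origin of the symmetric space that pass within bounded distance of the orbit point of $\gamma$. The *conical limit set* $\Lambda^{\rm con}_\theta(\Gamma)$ consists of the points of $\mathcal F_\theta$ that, for some $R$, lie in the projection of $\mathcal O_R(\gamma)$ for infinitely many $\gamma\in\Gamma$.

**Theorem A.** *For every Zariski dense discrete subgroup $\Gamma<\mathrm{SL}_d(\mathbb R)$ and every $\theta$,*
$$\dim_H\Lambda^{\rm con}_\theta(\Gamma)=s_\theta(\Gamma).$$

We assume no finite generation, regularity or transversality. If $\Gamma$ is $\theta$-Anosov, every limit point is conical [KLP], so Theorem A gives the dimension of the whole limit set. Zariski density cannot simply be dropped. A cocompact Fuchsian group in the upper left block of $\mathrm{SL}_3(\mathbb R)$ has a circle as its projective limit set, but has affinity exponent $3/2$.

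Now let $\mu$ be a finitely supported probability measure on $G$. Call it *Zariski dense* if its support generates a Zariski dense group. Let $w_n$ be a product of $n$ independent samples of $\mu$, let $\lambda=\lim\kappa(w_n)/n$, and let $\nu_\theta$ be the stationary measure on $\mathcal F_\theta$. Define
$$h_{\rm RW}=\lim_n\tfrac1nH(w_n),\qquad h_*=\sup_{C>0}\limsup_n\tfrac1nH\big(\lfloor e^{Cn}w_n\rfloor\big),$$
where the integer part is taken entrywise. If distinct values of $w_n$ are $e^{-O(n)}$-separated, then $h_*=h_{\rm RW}$. This holds when the support of $\mu$ lies in a discrete group or has algebraic entries.

**Theorem B.** *Let $\mu$ be finitely supported and Zariski dense. For every $\theta$, the Furstenberg entropy of $\nu_\theta$ equals $\min\{h_*,\sum_{\alpha\in\Phi_\theta}\alpha(\lambda)\}$, and*
$$\dim\nu_\theta=\max\{s\le|\Phi_\theta|:\ \psi_s(\lambda)\le h_*\}.$$

In particular, with no separation hypothesis, $\dim\nu_\theta$ equals the Lyapunov (Kaplan–Yorke) dimension, which is defined using the Furstenberg entropy. We do not claim that $h_*$ can always be replaced by $h_{\rm RW}$. The analogue of that statement for self-similar measures on the line was proved recently [O, KK].

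### 1.2. Previous results

For Anosov groups, the affinity exponent was known to bound the dimension from above [PSW2, LL2]. Equality was known under additional geometric hypotheses such as hyperconvexity [PSW1, CZZ, Y]. The best general result, due to Li–Pan–Xu and Jiao–Li–Pan–Xu [LPX, JLPX], gives equality for irreducible Anosov subgroups of $\mathrm{SL}_3(\mathbb R)$ acting on the projective plane.

For stationary measures, Rapaport [R] and Ledrappier–Lessa [LL1] proved exact dimensionality and the upper bound by the Lyapunov dimension. Equality is proved in [LL1] for Hitchin groups and left open in general. Under exponential separation, the formula with $h_{\rm RW}$ was known for $d=2$ [HS] and for the projective plane [LPX].

Li–Pan–Zhang [LPZ] recently extended the planar theorem of [BHR] to self-affine sets and measures in $\mathbb R^d$. As they note, their method does not compute the Furstenberg entropy. Flag varieties also present two further difficulties: the root directions are only partially ordered, and they do not commute.

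To our knowledge, Theorem A is new for every $d\ge3$, and for $d\ge4$ it is new even for Anosov groups acting on projective space. Theorem B is new for $d\ge4$, and for the full flag variety when $d=3$.

### 1.3. Plan

Ledrappier and Lessa attach an entropy $h(S)$ to each quotient $N/U_S$ of the open Bruhat cell. We show that each of these entropies is as large as possible.

- **Normal $U_S$ (§§3–4).** We use the entropy growth scheme of [H, BHR, LPX]. Several central directions compete. The central limit theorem separates them on windows of length $\sqrt n$, which reduces the problem to the line.
- **Non-normal $U_S$ (§5).** We show that the fibres shear a direction of full dimension into new directions. This step is in the spirit of the high entropy method [EK].
- **Limit sets (§6).** We construct free semigroups in the spirit of [BJ, S1, JLPX]. A counting argument replaces transversality.

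## 2. Coordinates and the entropy of boxes

In §§2–5, $\mu$ is as in Theorem B. Put $\chi_\alpha=\alpha(\lambda)$ and $\chi(S)=\sum_{\alpha\in S}\chi_\alpha$.

### 2.1. Random walks

Let $(g_n)_{n\in\mathbb Z}$ be independent with law $\mu$, and let $T$ be the shift. Write $\mathbf g_n=(g_1,\dots,g_n)$ and $w_n=g_1\cdots g_n$. We use the following standard facts [BQ].

**(R1)** All $\chi_\alpha$ are positive. There are random flags $x$ and $V$, depending on $(g_n)_{n\ge1}$ and $(g_n)_{n\le0}$ respectively, with $x\circ T=g_1^{-1}x$ and $V\circ T=g_1^{-1}V$. Their laws $\nu$ and $\nu^-$ are the unique stationary measures of $\mu$ and of its inverse. Both give zero mass to proper algebraic subsets of $\mathcal F$.

**(R2)** (Guivarc'h; [BQ, Theorem 14.1].) Let $P$ be a linear or quadratic form on $\wedge^k\mathbb R^d$ whose maximum modulus on unit decomposable vectors is $1$. Under $\nu$ or $\nu^-$, the probability that $|P|<\rho$ at the $k$-plane of the flag is at most $C\rho^c$, uniformly in $P$. For quadratic forms, apply the cited theorem to the irreducible representation spanned by the squares of decomposable vectors.

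**(R3)** ([GG]; [BQ, Chapter 13].) The vector $(\kappa(w_n)-n\lambda)/\sqrt n$ converges in law to a nondegenerate Gaussian on $\{\sum a_i=0\}$.

Let $N$ be the group of lower unitriangular matrices. For $\xi\in Nx_0$, define $L(\xi)\in N$ by $\xi=L(\xi)x_0$. Put $\mathbb R^{\ge l}=\mathrm{span}(e_l,\dots,e_d)$. Choose measurably $k(V)\in\mathrm{SO}(d)$ carrying the flag $(\mathbb R^{\ge l})_l$ to $V$, and set
$$u=L(k(V)^{-1}x).$$

For $g\in G$, the matrix $k(V)^{-1}g\,k(g^{-1}V)$ is lower triangular. Let $\sigma(g,V)\in\mathbb R^d$ list the logarithms of the moduli of its diagonal entries. For $g=w_n$, write this matrix as $p_na_n$ with $p_n\in N$ and $a_n$ diagonal, and put $\sigma_n=\sigma(w_n,V)$. Then
$$u=p_n\,a_n\,(u\circ T^n)\,a_n^{-1}.\tag{2.1}$$
Given $(V,\mathbf g_n)$, the law of $u\circ T^n$ depends only on $V\circ T^n$. Conjugation by $a_n$ multiplies the entry in position $\alpha$ by $\pm e^{-\alpha(\sigma_n)}$.

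By (R2) applied to minors, $\log\|u\|$ has exponential tails uniformly in $V$, and $|\sigma(g,V)-\kappa(g)|$ has exponential tails uniformly in $g$. The additive cocycle $\sigma_n$ has bounded increments. Hence $\sigma_n/n\to\lambda$ almost surely and in $L^1$, and (R3) also holds for $\sigma_n$.

### 2.2. Partial entropies

Call $S\subset\Phi$ *admissible* if every root that is a sum of two roots outside $S$ is outside $S$. Equivalently,
$$U_S=\{b\in N:b_\alpha=0\text{ for all }\alpha\in S\}$$
is a group. These groups are exactly the algebraic subgroups of $N$ normalized by the diagonal matrices. Call $S$ *lower* if it contains all subintervals of its members. In that case $U_S$ is normal in $N$.

For admissible $S$, column reduction writes each $b\in N$ uniquely as
$$b=sz,\qquad z\in U_S,\qquad s\in N,\quad s_\alpha=0\ \text{ for }\alpha\notin S.\tag{2.2}$$
Both factors are polynomial in $b$. Put
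$$y_S=uU_S\in N/U_S,\qquad h(S)=I(g_1;y_S\mid V).$$
By (2.1) and the chain rule,
$$I(\mathbf g_n;y_S\mid V)=n\,h(S).\tag{2.3}$$

Admissible sets correspond to the admissible topologies of [LL1]. Under this correspondence, $N/U_S$ is the configuration space over $V$ and $h(S)$ is the entropy defined there. We use Theorem 1.6, Proposition 2.1 and Theorem 2.2 of [LL1], in the arXiv numbering.

**(L1)** If $S$ and $S\setminus\{\alpha\}$ are admissible, with $\alpha\in S$, then the conditional law of $y_S$ given $(V,y_{S\setminus\{\alpha\}})$ lives on a line. It is almost surely exact dimensional, of dimension $(h(S)-h(S\setminus\{\alpha\}))/\chi_\alpha$.

**(L2)** Any admissible sets $S'\subset S$ are joined by a chain of admissible sets that adds one root at a time, in nondecreasing order of $\chi_\alpha$.

**(L3)** The Furstenberg entropy of $\nu_\theta$ is $h(\Phi_\theta)$. The measure $\nu_\theta$ is exact dimensional, and its dimension is the sum of the dimensions in (L1) along such a chain from $\emptyset$ to $\Phi_\theta$.

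In particular,
$$0\le h(S)-h(S')\le\chi(S\setminus S')\qquad(S'\subset S).\tag{2.4}$$
Call $S$ *full* if $h(S)=\chi(S)$. By (2.4), admissible subsets of full sets are full. By (L3), Theorem B follows from the next statement.

**Theorem C.** *For every admissible $S$, $\ h(S)=\min\{h_*,\chi(S)\}$.*

### 2.3. Boxes

Call $r:\Phi\to\mathbb R$ *subadditive* if $r_{\alpha+\beta}\le r_\alpha+r_\beta$ whenever $\alpha+\beta$ is a root. We identify $a\in\mathbb R^d$ with the additive function $\alpha\mapsto\alpha(a)$. For subadditive $r$ and $K\ge1$, put
$$B_K(r)=\{b\in N:|b_\alpha|\le Ke^{-r_\alpha}\text{ for all }\alpha\}.$$
Products of two elements of $B_K(r)$, and inverses, lie in $B_{CK^C}(r)$, where $C=C(d)$.

A maximal disjoint family of left translates of $B_1(r)$ therefore yields a partition $\mathcal P(r)$ of $N$ in which each cell lies between $bB_1(r)$ and $bB_C(r)$ for some $b$. Comparing Haar volumes shows that a left translate of $B_K(r)$ meets at most $CK^C$ cells. We write $\mathcal P(r)(b)$ for the cell of $b$. For lower $S$, the same construction gives partitions $\mathcal P_S(r)$ of the group $N/U_S$.

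We say that $\mathcal A$ *determines $Z$ up to $m$* if $H(Z\mid\mathcal A)\le m$. Such assertions will come from the following count. If $K\ge2$ is random, and $\mathcal A$ and $\lceil\log K\rceil$ together leave at most $K^{O(1)}$ possibilities for $Z$, then $H(Z\mid\mathcal A)=O(\mathbb E\log K)$.

For subadditive $r\ge0$ and $\tau\ge0$, the set $S_\tau(r)=\{\alpha:r_\alpha>\tau\chi_\alpha\}$ is admissible. The following is a Ledrappier–Young formula for boxes of any shape.

**Proposition 2.1.** *For subadditive $r\ge0$ and $t\ge0$,*
$$H\big(\mathcal P(nr)(u)\mid V,\mathbf g_{\lfloor tn\rfloor}\big)=n\int_t^\infty h(S_\tau(r))\,d\tau+o(n).$$

*Proof.* Let $m=\lfloor tn\rfloor$. Given $(V,\mathbf g_m)$, formula (2.1) identifies the cell of $u$ with the cell of $u\circ T^m$ in a partition into boxes of shape $nr-\sigma_m$. Replacing this shape by $n(r-t\chi)$ changes the entropy by $o(n)$. Replacing it next by its positive part, which is also subadditive, costs $O(1)$ because $\mathbb E\log\|u\|<\infty$. So the assertion for $(r,t)$ is equivalent to the assertion for $((r-t\chi)^+,0)$.

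We prove the case $t=0$ by induction on the size of $S=\{\alpha:r_\alpha>0\}$. The empty case is trivial. Let $t_0=\min_{\alpha\in S}r_\alpha/\chi_\alpha$, $m=\lfloor t_0n\rfloor$ and $Z=\mathcal P(nr)(u)$. By induction the assertion holds for $(r,t_0)$. It remains to prove
$$I(\mathbf g_m;Z\mid V)=m\,h(S)+o(n).$$
By (2.2), $y_S$ determines $Z$ up to $O(1)$, so (2.3) gives the upper bound.

For the lower bound, choose a point $\hat u$ in each cell. For the cell $Z$ we have $\hat u=usz$ as in (2.2), with $s\in B_C(nr)$. The triple $(V,\mathbf g_k,Z)$ determines the coset
$$\hat y_k=a_k^{-1}p_k^{-1}\hat u\,a_kU_S=(u\circ T^k)(a_k^{-1}sa_k)U_S.$$
Fix $\varepsilon>0$. Then $a_k^{-1}sa_k\to I$ in probability, uniformly for $k\le(1-\varepsilon)m$.

Approximate the conditional law of $g_1$ given $(V,y_S)$ by a probability vector $q(\cdot\mid V,y)$ that is continuous in $(V,y)$ and bounded below, so that
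$$\mathbb E[-\log q(g_1\mid V,y_S)]\le H(g_1\mid V,y_S)+\varepsilon.$$
Gibbs' inequality gives, uniformly for these $k$,
$$H(g_{k+1}\mid V,\mathbf g_k,Z)\le\mathbb E[-\log q(g_{k+1}\mid V\circ T^k,\hat y_k)]\le H(g_1\mid V,y_S)+\varepsilon+o(1).$$
Thus $I(g_{k+1};Z\mid V,\mathbf g_k)\ge h(S)-\varepsilon-o(1)$. Sum over $k$ and let $\varepsilon\to0$. ∎

Taking $r=\chi$ gives $H(\mathcal P(n\chi)(u)\mid V)=nh(\Phi)+o(n)$. For large $C$, the pair $(V,\lfloor e^{Cn}w_n\rfloor)$ confines $p_n$ to a translate of $B_1(n\chi)$. By (2.1), it therefore determines $\mathcal P(n\chi)(u)$ up to $o(n)$. Hence $h(\Phi)\le h_*$. With (2.4), this proves the upper bound in Theorem C.

## 3. Entropy growth in a central direction

Let $S$ be a nonempty lower set, and let $\alpha\in S$ be maximal under inclusion of intervals. Then $S'=S\setminus\{\alpha\}$ is lower. The kernel of $N/U_S\to N/U_{S'}$ is the central one-parameter subgroup $z_\alpha(\mathbb R)$ corresponding to $\alpha$.

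Let $\nu_S^V$ be the law of $y_S$ given $V$. For a probability measure $\vartheta$ on $\mathbb R$, let $\nu_S^V*\vartheta$ denote convolution along $z_\alpha$. Put $\gamma=(h(S)-h(S'))/\chi_\alpha$.

**Lemma 3.1.**

(a) *For almost every $V$, $\ \liminf_M\frac1MH(\nu_S^V,\mathcal P_S(M\chi))\ge h(S)$.*

(b) *Suppose $\gamma<1$, and let $c,c'>0$. There is $\varepsilon_0>0$ such that, for all large $M$, the following holds for $V$ outside a set of probability $c'$. If $\vartheta$ is supported in an interval of length less than $1$ and has entropy at least $cM$ at scale $e^{-M\chi_\alpha}$, then*
$$H(\nu_S^V*\vartheta,\mathcal P_S(M\chi))\ge(h(S)+\varepsilon_0)M.$$

*Proof.* Let $\eta$ be the conditional law of $u_\alpha$ given $(V,y_{S'})$. Let $\mathcal D_i$ be the dyadic partition of $\mathbb R$ of level $i$, and put $l=\lfloor M\chi_\alpha/\log2\rfloor$. By the chain rule,
$$H(\nu_S^V*\vartheta,\mathcal P_S(M\chi))\ge H(\nu_{S'}^V,\mathcal P_{S'}(M\chi))+\int H(\eta*\vartheta,\mathcal D_l)\,d\nu_{S'}^V-O(1).\tag{3.1}$$
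By (L1), $H(\eta,\mathcal D_l\mid\mathcal D_0)/(l\log2)\to\gamma$ almost surely. Taking $\vartheta$ to be a point mass proves (a) by induction on $|S|$.

For (b), put $e_i(\eta)=H(\eta,\mathcal D_{i+m}\mid\mathcal D_i)/(m\log2)\in[0,1]$. We claim that
$$\lim_{m\to\infty}\limsup_{l\to\infty}\frac1l\sum_{i<l}\mathbb E|e_i(\eta)-\gamma|=0.\tag{3.2}$$
The averages of $\mathbb Ee_i(\eta)$ tend to $\gamma$ by telescoping, so it suffices to bound $(\gamma-e_i(\eta))^+$.

Let $\tau_i$ be the first $k\ge0$ with $\alpha(\sigma_k)\ge i\log2$. By (2.1), conditioning further on $\mathbf g_{\tau_i}$ expresses $\eta$ as a mixture of affine images of $\eta\circ T^{\tau_i}$, with ratios comparable to $2^{-i}$ in modulus. Concavity of conditional entropy gives
$$\mathbb E(\gamma-e_i(\eta))^+\le\mathbb E[F_m\circ T^{\tau_i}]+O(1/m),\qquad F_m=|\gamma-e_0(\eta)|.$$
Each $k$ equals $\tau_i$ for only boundedly many $i$, and $\tau_l\le Cl$ with probability tending to $1$. So the average of the right side over $i<l$ is at most $C\,\mathbb EF_m+O(1/m)+o(1)$. Since $\mathbb EF_m\to0$, this proves (3.2).

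Hochman's inverse theorem [H, Theorem 2.7] gives the following. For all $\varepsilon>0$ and $m$ there is $\varepsilon_1>0$ with this property: if $l$ is large, $\eta'$ and $\vartheta$ are probability measures on $[0,1)$, and
$$H(\eta'*\vartheta,\mathcal D_l)<H(\eta',\mathcal D_l)+\varepsilon_1l,$$
then all but $\varepsilon l$ of the indices $i<l$ satisfy $e_i(\eta')>1-\varepsilon$ or $e_i(\vartheta)<\varepsilon$.

Apply this to the normalized restrictions of $\eta$ to the cells of $\mathcal D_0$. The quantity $e_i(\eta)$ is the average of its values on these restrictions, and convolution never lowers entropy by more than $O(1)$. It follows that
$$\frac1l\sum_{i<l}(1-e_i(\eta))\,e_i(\vartheta)\ge3\varepsilon\ \Longrightarrow\ H(\eta*\vartheta,\mathcal D_l)\ge H(\eta,\mathcal D_l\mid\mathcal D_0)+\varepsilon\varepsilon_1l-O(1).\tag{3.3}$$

Translate $\vartheta$ into $[0,1)$. The average of $e_i(\vartheta)$ is then at least $c/\chi_\alpha-o(1)$. Take $\varepsilon=(1-\gamma)c/(5\chi_\alpha)$. By (3.2) and Markov's inequality, we can fix $m$ with the following property for large $M$: for $V$ outside a set of probability $c'/2$, at least half of the fibres satisfy $\frac1l\sum_{i<l}|e_i(\eta)-\gamma|\le\varepsilon$. On these fibres (3.3) applies, and on the others convolution loses at most $O(1)$. Now (3.1) and (a) give (b). ∎

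## 4. Lower sets

**Proposition 4.1.** *Every lower set $S$ with $h(S)<h_*$ is full.*

*Proof.* Let $S$ be a minimal counterexample, and let $\mathcal M$ be its set of maximal roots. For $\alpha\in\mathcal M$, the set $S\setminus\{\alpha\}$ is full. So Lemma 3.1(b) applies to every $\alpha\in\mathcal M$. The members of $\mathcal M$ have distinct left endpoints, so they are linearly independent. Write $h=h(S)$ and $y=y_S$.

### Step 1. An upper bound for a sum of entropies

Let $R$ be a large constant, fixed in Step 2. Put $M=\lfloor\sqrt n\rfloor$, $J=\lceil Rn/M\rceil$ and $\bar\sigma_j=\lfloor\sigma_{n+jM}\rfloor\in\mathbb Z^d$. Define
$$Q_j=\big(\bar\sigma_j,\ \mathcal P_S(\bar\sigma_j)(y)\big),\qquad Q_j^+=\mathcal P_S(\bar\sigma_j+M\chi)(y).$$
We have $H(\bar\sigma_j)=O(\log n)$. By (2.1), $(V,\mathbf g_{n+jM})$ determines $Q_j$ up to $O(1)$. So (2.3) gives $H(Q_j\mid V)\le h(n+jM)+O(\log n)$. Lemma 3.1(a) gives $H(Q_0\mid V)\ge hn-o(n)$.

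Since $\mathbb E|\bar\sigma_{j+1}-\bar\sigma_j-M\lambda|=o(M)$, the variable $Q_{j+1}$ determines $(Q_j,Q_j^+)$ up to $o(M)$, uniformly in $j$. Telescoping gives
$$\sum_{j<J}H(Q_j^+\mid V,Q_j)\le hJM+o(n).\tag{4.1}$$
On the other hand, conditioning on $\mathbf g_{n+jM}$ and using (2.1) and Lemma 3.1(a) gives, uniformly in $j$,
$$H(Q_j^+\mid V,Q_j)\ge hM-o(M).\tag{4.2}$$
We will improve (4.2) by a fixed multiple of $M$ for a fixed proportion of the indices $j$. This will contradict (4.1).

### Step 2. Locating the remaining entropy of $w=w_n$

Let $\mathcal C=(\bar\sigma_0,\mathcal P_S(\bar\sigma_0)(p_nU_S))$. It is determined by $Q_0$ up to $O(1)$, so $H(\mathcal C\mid V)\le hn+o(n)$. Choose $\bar p\in N$, depending only on $\mathcal C$, that represents a point of this cell and has no nonzero off-diagonal entries outside $S$. Let $\bar a=e^{\bar\sigma_0}$. Since $U_S$ is normal, we can write
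$$k(V)^{-1}w=\bar p\,\bar a\,z\,g,$$
where $z\in U_S$ and $g=g(V,w)$ lies in a fixed compact set $\mathcal K\subset\mathrm{GL}_d(\mathbb R)$. Consequently,
$$y=\bar p\,\bar a\,L\big(g\,(x\circ T^n)\big)\,\bar a^{-1}U_S.\tag{4.3}$$

For $\beta=(i,l)\in\mathcal M$, let $J_\beta<\mathrm{GL}_d(\mathbb R)$ consist of the maps that preserve $\mathbb R^{\ge l}$ and $\mathbb R^{\ge i+1}$ and act as a scalar on the quotient. Let $\mathfrak m_\beta$ be a linear complement to its Lie algebra. The *$\beta$-block* of $b\in N$ is its submatrix with rows and columns in $[l,i]$. Taking this block is a homomorphism. We need two facts.

**(J1)** *The $\beta$-block of $L(\xi)$ is unchanged when $\xi$ is moved within $Nx_0$ by an element of $J_\beta$.* Indeed, this block describes the flag that $\xi$ induces on $\mathbb R^{\ge l}/\mathbb R^{\ge i+1}$.

**(J2)** *For $0\ne Z\in\mathfrak m_\beta$, the polynomial $b\mapsto(b^{-1}Zb)_\beta$ on $N$ is nonzero.* Its value is $\varphi(Z\xi)$, where $\xi$ is column $l$ of $b$ and $\varphi$ is row $i$ of $b^{-1}$. Here $\xi$ can be any vector of $\mathbb R^{\ge l}$ with $\xi_l=1$. Given $\xi$, the row $\varphi$ can be any functional that kills $\mathbb R\xi+\mathbb R^{\ge i+1}$ and has $\varphi(e_i)=1$. If the polynomial vanished, we would have $Z\xi\in\mathbb R\xi+\mathbb R^{\ge i+1}$ for all such $\xi$. Since $\mathbb R^{\ge l}/\mathbb R^{\ge i+1}$ has dimension at least two, $Z$ minus a scalar would map $\mathbb R^{\ge l}$ into $\mathbb R^{\ge i+1}$. Then $Z$ would lie in the Lie algebra of $J_\beta$.

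Embed each manifold $J_\beta\backslash\mathrm{GL}_d(\mathbb R)$ smoothly in a Euclidean space. Let $\mathcal C_t$ consist of $\mathcal C$ and, for each $\beta\in\mathcal M$, the dyadic cell of $J_\beta g$ at scale $e^{-t\chi_\beta}$. We claim that, for any $C_0$ and all sufficiently large $R$,
$$H\big(\lfloor e^{C_0n}w\rfloor\mid V,\mathcal C_{Rn}\big)=o(n).\tag{4.4}$$

Fix $\beta\in\mathcal M$. The group $J_\beta$ preserves some proper nonzero member $E$ of the flag $(\mathbb R^{\ge l})_l$. We have $g^{-1}E=w^{-1}V'$, where $V'$ is the member of $V$ of dimension $k=\dim E$.

Let $w,w'$ be two values of $w_n$, and put $A=w'w^{-1}$. If they give the same $\mathcal C_{Rn}$, then the quadratic map $\xi\mapsto(\wedge^kA\,\xi)\wedge\xi$, with values in $\wedge^2(\wedge^k\mathbb R^d)$, has norm at most $e^{O(n)-Rn\chi_\beta}$ at $V'$.

Suppose also that $\|w\pm w'\|\ge e^{-C_0n}$ for both signs. Then $A$ is at distance at least $e^{-O(n)}$ from the scalars. So it moves some line, and hence some $k$-plane, by at least $e^{-O(n)}$. The maximum of the quadratic map on unit decomposable vectors is therefore at least $e^{-O(n)}$.

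The implied constants do not depend on $R$, and there are only $e^{O(n)}$ pairs $w,w'$. By (R2), for large $R$ the probability that $V$ admits such a pair tends to $0$. This proves (4.4).

Since $h<h_*$, we can now fix $C_0$ and $R$ so that $H(\mathcal C_{JM}\mid V,\mathcal C_0)$ is at least a positive multiple of $n$, for infinitely many $n$. We consider only such $n$. Given $\mathcal C_{jM}$, the variable $\mathcal C_{(j+1)M}$ takes at most $e^{O(M)}$ values. By the chain rule, there is a constant $c>0$ such that at least $cJ$ indices $j<J$ have the following property.

**(∗)** The time $t=jM$ is at least $cn$, and there is $\alpha\in\mathcal M$ such that, with probability at least $c$, the conditional law of $J_\alpha g$ given $(V,\mathcal C_t)$ has entropy at least $cM$ at scale $\rho=e^{-(t+M)\chi_\alpha}$.

Fix such $j$ and $\alpha$. All estimates below are uniform in $j$.

### Step 3. An event on which the direction $\alpha$ dominates

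Sample $\tilde w$ from the conditional law of $w$ given $(V,\mathcal C_t)$, using fresh randomness. Put
$$\tilde g=g(V,\tilde w),\qquad q=g_{n+1}\cdots g_{n+t},\qquad x_*=x\circ T^{n+t},\qquad\mathcal A_0=(V,\tilde w,q).$$
For each $\beta\in\mathcal M$ we can write
$$J_\beta g=J_\beta\exp(Z_\beta)\tilde g,\qquad Z_\beta\in\mathfrak m_\beta,\qquad|Z_\beta|=O(e^{-t\chi_\beta}).$$
Here $Z_\beta$ is a uniformly bi-Lipschitz local coordinate for $J_\beta g$. The law of $Z_\alpha$ given $\mathcal A_0$ depends only on $(V,\tilde w)$. On the event in (∗), it has entropy at least $cM-O(1)$ at scale $\rho$.

The flag $\tilde V=q^{-1}\tilde w^{-1}V$ has law $\nu^-$. The matrix $\tilde gq\,k(\tilde V)$ is lower triangular. Write it as $pa$ with $p\in N$ and $a$ diagonal, and put $\tilde\sigma=\log|a|$ and $\tilde u=L(k(\tilde V)^{-1}x_*)$. Then
$$p_*:=L(\tilde gqx_*)=p\,a\tilde ua^{-1}.$$
By §2.1, both $\tilde\sigma-\kappa(q)$ and $\bar\sigma_j-\bar\sigma_0-\kappa(q)$ have uniform exponential tails. The flag $qx_*$ has law $\nu$ and is independent of $(V,\tilde w)$. So $p_*$ is tight, and since $t\ge cn$, we have $p-p_*\to0$ in probability.

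Consider the linear functional $\ell(Z)=(p^{-1}Zp)_\alpha$ on $\mathfrak m_\alpha$. Let $D=\dim\mathfrak m_\alpha$ and $\zeta=c/(8D)$. Let $\mathcal G$ be the $\mathcal A_0$-measurable event on which the following hold.

1. $\|p\|\le K$ and $|\tilde\sigma-t\lambda|\le KM$.
2. $-2\zeta M\le\alpha(\tilde\sigma)-t\chi_\alpha\le-\zeta M$, and $\beta(\tilde\sigma)\le(t-M)\chi_\beta$ for all $\beta\in\mathcal M\setminus\{\alpha\}$.
3. Given $\mathcal A_0$, the variable $\ell(Z_\alpha)$ has entropy at least $4\zeta M$ at scale $\rho$.
4. $\tilde V$ satisfies the conclusion of Lemma 3.1(b) for $\alpha$, with $\zeta$ in place of $c$.

We claim that, for suitable constants $K$ and $\varepsilon_0$, the probability of $\mathcal G$ is at least a constant $c_1>0$.

The roots in $\mathcal M$ are linearly independent, and $M/\sqrt t$ is bounded above and below. By (R3), with probability at least some $c_2>0$, the vector $\kappa(q)$ satisfies the inequalities in condition 2 with a margin $\zeta M/4$. This event is independent of the event in (∗). So condition 2 and the event in (∗) hold together with probability at least $cc_2-o(1)$. We can make conditions 1 and 4 fail with total probability less than $cc_2/4$.

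It remains to treat condition 3. Fix $(V,\tilde w)$ in the event in (∗). Consider functionals on $\mathfrak m_\alpha$ that obey the norm bound implied by condition 1. Call one *bad* if its value at $Z_\alpha$ has entropy less than $4\zeta M$ at scale $\rho$.

No $D$ bad functionals can have determinant of modulus at least $1/M$. Otherwise $Z_\alpha$ would have entropy at most $cM/2+O(\log M)$. So there is a unit vector $Z_0=Z_0(V,\tilde w)$ on which every bad functional is $O(M^{-1/D})$. By (J2), (R1), and compactness of $\mathcal K$ and of the unit sphere,
$$\mathbb P\big(|(p_*^{-1}Z_0p_*)_\alpha|<\varepsilon\big)\to0\quad\text{as }\varepsilon\to0,$$
uniformly in $n$. Since $p-p_*\to0$ in probability, $\ell$ is bad with probability $o(1)$. This proves the claim.

### Step 4. Linearization and entropy gain

Work on $\mathcal G\cap\{\|\tilde u\|\le e^M\}$. There $p_*=p+O(e^{-c_3n})$ for some $c_3>0$. Put $b=p_*^{-1}L(gqx_*)$. By (J1), the $\beta$-block of $b$ equals that of $L(\exp(p_*^{-1}Z_\beta p_*)x_0)$. Thus, for every subinterval $\beta'$ of $\beta\in\mathcal M$,
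$$b_{\beta'}=(p_*^{-1}Z_\beta p_*)_{\beta'}+O(|Z_\beta|^2).$$
Passing to $a^{-1}ba$ multiplies this entry by $\pm e^{\beta'(\tilde\sigma)}$. After decreasing $c_3$, the entries of $a^{-1}ba$ in $S$ are as follows.

- At a non-maximal root, the entry is $O(e^{-c_3n})$, by condition 1.
- At $\beta\in\mathcal M\setminus\{\alpha\}$, it is $O(e^{-M\chi_\beta})$, by condition 2.
- At $\alpha$, it is $v+O(e^{-c_3n})$, where $v=\pm e^{\alpha(\tilde\sigma)}\ell(Z_\alpha)$ and the sign depends only on $a$.

By (4.3), in the group $N/U_S$ we therefore have
$$y\in\Psi\big(\tilde u\,z_\alpha(v)\,B_C(M\chi)\big),\qquad\Psi(y')=\bar p\,\bar a\,p\,a\,y'\,(\bar aa)^{-1}.\tag{4.5}$$
The map $\Psi$ is $\mathcal A_0$-measurable. It is conjugation by $\bar aa$ followed by a left translation, and $\log|\bar aa|-\bar\sigma_j$ has uniform exponential tails.

Given $\mathcal A_0$, the variables $v$ and $\tilde uU_S$ are independent, and the latter has law $\nu_S^{\tilde V}$. On $\mathcal G$ we have $|v|=O(e^{-\zeta M})$. By conditions 2 and 3, $v$ has entropy at least $4\zeta M-2\zeta M-O(1)\ge\zeta M$ at scale $e^{-M\chi_\alpha}$. By condition 4, the $\mathcal P_S(M\chi)$-cell of $\tilde uz_\alpha(v)$ then has conditional entropy at least $(h+\varepsilon_0)M$.

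Let $\mathcal A$ reveal $\mathcal A_0$ and, outside $\mathcal G$, also $w$. Use (4.5) on $\mathcal G$ and (2.1) outside it. These show that $\mathcal A$ determines $Q_j$ up to $O(\log n)$. They also show that $(\mathcal A,Q_j,Q_j^+)$ determines, up to $O(1)$, the $\mathcal P_S(M\chi)$-cell of $\tilde uz_\alpha(v)$ on $\mathcal G$, and that of $y\circ T^{n+t}$ outside $\mathcal G$.

The omitted event $\|\tilde u\|>e^M$ does not affect these counts. Its probability is exponentially small in $M$, while the logarithms of all the norms involved are $O(n)$ in $L^2$.

Applying Lemma 3.1(a) outside $\mathcal G$, we obtain
$$H(Q_j^+\mid V,Q_j)\ge H(Q_j,Q_j^+\mid\mathcal A)-O(\log n)\ge hM+c_1\varepsilon_0M-o(M).$$
This holds for at least $cJ$ indices. Together with (4.2), it contradicts (4.1). ∎

## 5. Proof of Theorem C

Call an admissible set *deficient* if $h(S)<\min\{h_*,\chi(S)\}$, and suppose one exists. Among the deficient sets with smallest $h(S)$, choose $S$ maximal under inclusion. Then:

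**(D1)** Every admissible $S''\supsetneq S$ has $h(S'')>h(S)$.

**(D2)** Every admissible $S'\subsetneq S$ has $h(S)-h(S')<\chi(S\setminus S')$. Otherwise $S'$ would be deficient with smaller entropy.

**(D3)** Every lower subset of $S$ is full, by Proposition 4.1.

Write $U=U_S$, $y=y_S$ and $S^c=\Phi\setminus S$. Put $\mathcal E(r)=\int_0^\infty h(S_\tau(r))\,d\tau$.

### Step 1. Choice of box shapes

For $\alpha,\alpha'\in S$, write $\alpha\preceq\alpha'$ if $\alpha'=\beta+\alpha+\beta'$, where $\beta,\beta'\in S^c\cup\{0\}$ are attached at the two ends of the interval $\alpha$. This is a partial order. Define
$$r_\alpha=\max\{\chi_{\alpha'}:\alpha'\succeq\alpha\}\quad(\alpha\in S),\qquad r_\alpha=0\quad(\alpha\in S^c).$$

The function $r$ is subadditive. To see this, let $\alpha=\alpha_1+\alpha_2\in S$, and let $\alpha'=(\beta+\alpha_1)+(\alpha_2+\beta')$ attain $r_\alpha$. If both brackets lie in $S$, then $\chi_{\alpha'}\le r_{\alpha_1}+r_{\alpha_2}$. If the first lies in $S^c$, then $\alpha'\succeq\alpha_2$, so $\chi_{\alpha'}\le r_{\alpha_2}$. The remaining case is symmetric.

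Let $S_0\subset S$ be the set where $r_\alpha/\chi_\alpha$ is largest. Since $r$ is subadditive and $\chi$ is additive, $S_0$ is lower. So it is full by (D3), and it contains a simple root $\delta$. Put
$$\rho=r_\delta,\qquad\Omega=\{\alpha\succeq\delta:r_\alpha=\rho\}.$$
The set $\Omega$ contains $\delta$, and it contains a root $\alpha_0$ with $\chi_{\alpha_0}=\rho$.

Fix $0<\zeta<\varepsilon$, with $\varepsilon$ sufficiently small. Write $|\alpha|$ for the length of the interval $\alpha$. Define $f_\alpha=r_\alpha+\varepsilon(d-|\alpha|)$ on $S\setminus\Omega$, and $f=r$ elsewhere. Put
$$c=f-\zeta1_\Omega,\qquad f^\sharp=f+\zeta1_{S^c},\qquad c^\sharp=c+\zeta1_{S^c},\qquad e=f^\sharp-\zeta1_{\{\delta\}}.$$
These functions have two properties.

**(P1)** If $\alpha\preceq\alpha'$, then $f_{\alpha'}\le f_\alpha$ and $c_{\alpha'}\le c_\alpha$. If $r_{\alpha'}<r_\alpha$, this holds because $\varepsilon$ is small. If $r_{\alpha'}=r_\alpha$, it holds because $|\alpha'|\ge|\alpha|$ and because $\alpha\in\Omega$ implies $\alpha'\in\Omega$.

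**(P2)** If $\alpha,\beta,\alpha+\beta\in S$, then at most one of $\alpha,\beta$ lies in $\Omega$, since every member of $\Omega$ contains $\delta$. Consequently $f_{\alpha+\beta}\le f_\alpha+f_\beta-\varepsilon$.

It follows that $f,c,f^\sharp,c^\sharp,e$ are nonnegative and subadditive. For $e$, when $\delta$ is added to a root of $S^c$, the loss of $\zeta$ at $\delta$ is offset by the value $\zeta$ on $S^c$.

The sets $S_\tau(f^\sharp)$ and $S_\tau(e)$ differ only for $(\rho-\zeta)/\chi_\delta\le\tau<\rho/\chi_\delta$, and then only by $\delta$. For those $\tau$ both lie in $S_0$, so both are full. Hence
$$\mathcal E(f^\sharp)-\mathcal E(e)=\zeta.\tag{5.1}$$
For $1-\zeta/\rho\le\tau<1$, we have $S_\tau(f)=S$ and $\alpha_0\notin S_\tau(c)$. Using (D2) for these $\tau$, and (2.4) for the others, gives
$$\mathcal E(f)-\mathcal E(c)<\zeta|\Omega|.\tag{5.2}$$
Thus the direction $\delta$ has full entropy, while the directions in $\Omega$ together do not. We will contradict this by moving along the fibres of $u\mapsto y$.

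### Step 2. The fibres move $\delta$ in all available directions

Let $u^1,u^2,\dots$ be conditionally independent copies of $u$ given $(V,y)$. Let $E_\alpha$ be the elementary matrix in position $\alpha$. The group $U$ acts on $\mathrm{Lie}(N)/\mathrm{Lie}(U)$. The smallest invariant subspace containing $E_\delta$ is $\mathcal W_0=\mathrm{span}\{E_\alpha:\alpha\succeq\delta\}$.

**Claim 1.** *Almost surely, the vectors $\mathrm{Ad}((u^1)^{-1}u^i)E_\delta$, $i\ge1$, span $\mathcal W_0$.*

Let $\mathcal W(V,u)\subset\mathcal W_0$ be the span of the vectors $\mathrm{Ad}(u^{-1}u')E_\delta$, as $u'$ ranges over the support of the law of $u$ given $(V,y)$. This is the span in the claim, and it contains $E_\delta$.

Conditioning further on $g_1$ can only shrink the support. So (2.1) gives $\mathrm{Ad}(a_1)(\mathcal W\circ T)\subset\mathcal W$. The two dimensions have the same law, so equality holds almost surely.

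Put $\mathcal W$ in reduced echelon form in the basis $(E_\alpha)$. The pivot set is invariant, hence constant by ergodicity. An entry $\xi$ in the row with pivot $\alpha$ and in a column $\beta\ne\alpha$ satisfies
$$|\xi|=e^{(\alpha-\beta)(\sigma_n)}\,|\xi\circ T^n|.$$
The event $\xi\ne0$ is invariant. If it had probability one, $(\alpha-\beta)(\sigma_n)$ would be tight, contrary to (R3). So $\mathcal W$ is almost surely a fixed coordinate subspace.

Since $\mathcal W(V,u^1)=\mathrm{Ad}((u^1)^{-1}u^2)\mathcal W(V,u^2)$, the element $(u^1)^{-1}u^2$ almost surely lies in the stabilizer of $\mathcal W$ in $U$. This stabilizer is algebraic and normalized by the diagonal matrices. So it equals $U_{S''}$ for some admissible $S''\supset S$.

Thus $y_{S''}$ is a function of $(V,y)$, and $h(S'')=h(S)$. By (D1), $S''=S$. So $\mathcal W$ is $U$-invariant, which proves the claim.

### Step 3. Local coordinates

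Fix $o\in N$. For $u'\in N$, write $o^{-1}u'=s'z'$ as in (2.2), and define two vectors in $\mathbb R^\Omega$:
$$v(u')=e^{n\rho}s'|_\Omega,\qquad\ell(u')=(\mathrm{Ad}(z')E_\delta)|_\Omega.$$
The first depends only on $u'U$. The second is polynomial in $o^{-1}u'$ and has $\delta$-coordinate $1$.

In this step, $K\ge2$ bounds the norms of $o,u',u''$. Implied constants may be powers of $K$, and $B(\cdot)$ stands for $B_{K^{O(1)}}(\cdot)$.

**Claim 2.** *Let $u',u''\in oB(nc)$.*

(i) *$(u')^{-1}u''\in B(nf)$ if and only if $v(u'')-v(u')=O(1)$.*

(ii) *If $(u')^{-1}u''\in B(ne)$, then $v(u'')-v(u')=t\,\ell(u')+O(1)$ for some $t=O(e^{\zeta n})$.*

By (P1) and (P2), $c^\sharp_\alpha+c^\sharp_\beta\ge\rho$ whenever $\alpha+\beta\in\Omega$. Hence
$$(b_1b_2)|_\Omega=b_1|_\Omega+b_2|_\Omega+O(e^{-n\rho})\qquad(b_1,b_2\in B(nc^\sharp)).\tag{5.3}$$
The factors $z',z''$ are bounded elements of $U$, so they lie in $B(nf)$. The factors $s',s''$ lie in $B(nc^\sharp)$.

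Therefore $(u')^{-1}u''\in B(nf)$ exactly when $(s')^{-1}s''\in B(nf)$. This is a condition only on the entries in $\Omega$, so (5.3) gives (i).

For (ii), let $b=(u')^{-1}u''$ and $b'=z'b(z')^{-1}$. For $\alpha'\in S$, the entry $b'_{\alpha'}$ is a combination, with bounded coefficients, of the entries $b_\alpha$ with $\alpha\preceq\alpha'$. Also $b'=I+O(e^{-\zeta n})$. By (P1), it follows that $b'\in B(nc^\sharp)$ and
$$b'|_\Omega=b_\delta\,\ell(u')+O(e^{-n\rho}).$$
Now $s'b'=s''z$ for some $z\in U$. Since $s'b'=I+O(e^{-\zeta n})$, we have $z=I+O(e^{-\zeta n})$, so $z\in B(nc^\sharp)$. Applying (5.3) to both products gives (ii), with $t=e^{n\rho}b_\delta$.

### Step 4. The contradiction

Let $Q$ be the $\mathcal P(nc)$-cell of the representative of $y$ given by (2.2). Take $o$ to be a chosen point of $Q$. Then $Q$ and $v=v(u)$ are functions of $y$, and $|v|\le Ce^{\zeta n}$ with $C$ deterministic. Put $X=\lfloor v\rfloor\in\mathbb Z^\Omega$.

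The variables $Q$ and $\mathcal P(nc)(u)$ determine each other up to $O(1)$. By Claim 2(i), $\mathcal P(nf)(u)$ determines $(Q,X)$ up to $O(1)$. So Proposition 2.1 gives
$$H(X\mid V,Q)\le n\big(\mathcal E(f)-\mathcal E(c)\big)+o(n).\tag{5.4}$$

Let $D_i=\mathcal P(n\zeta1_\Phi)(u^i)$ and $G_i=\mathcal P(ne)(u^i)$. Let $\ell_i$ be the value of $\ell$ at a chosen point of $D_i$. It differs from $\ell(u^i)$ by at most $e^{-\zeta n}$ times a polynomial in $\|u^i\|$. Let $X_i$ be the integer part of the orthogonal projection of $v$ onto $\ell_i^\perp$.

By Claim 2(ii), $G_i$ determines $(Q,D_i,X_i)$ up to $O(1)$. Since $\max(f,e)=f^\sharp$, Claim 2(i) shows that $(G_i,Q,X)$ determines $\mathcal P(nf^\sharp)(u^i)$ up to $O(1)$. By (5.1),
$$H(X\mid V,Q,D_i,X_i)\ge H(\mathcal P(nf^\sharp)(u^i)\mid V)-H(G_i\mid V)-O(1)=\zeta n-o(n).\tag{5.5}$$

We next show that $D_i$ carries almost no information about $y$ beyond $Q$. We may take $u^i=u$. Let $m=\lfloor n/2\rfloor$. Since $\zeta$ is small, Proposition 2.1 gives $H(D_i\mid V,\mathbf g_m)=o(n)$. Since $S_\tau(c)=S$ for $\tau\le1/2$, it also gives $I(\mathbf g_m;Q\mid V)=m\,h(S)+o(n)$. By (2.3), $I(\mathbf g_m;y\mid V,Q)=o(n)$. Hence $I(D_i;y\mid V,Q)=o(n)$.

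Fix $k$ and put $\mathcal Z=(V,Q,D_1,\dots,D_k)$. The $D_i$ are conditionally independent given $(V,y)$, so
$$I(D_1,\dots,D_k;y\mid V,Q)\le\sum_{i\le k}I(D_i;y\mid V,Q)=o(n).$$
Therefore (5.5) survives conditioning on all of them:
$$H(X\mid\mathcal Z,X_i)\ge\zeta n-o(n).$$
Let $\phi_i(\mathcal Z)$ be the entropy of $X$ given $X_i$, under the conditional law given $\mathcal Z$. Since $X_i$ confines $v$ to a bounded neighbourhood of a line, $\phi_i\le\zeta n+O(1)$ everywhere. Thus $\phi_i/n\to\zeta$ in $L^1$.

Consider the $\mathcal Z$-measurable event that some $|\Omega|$ of the vectors $\ell_1,\dots,\ell_k$ form a basis whose matrix and inverse have norm at most $R$. Write $o^{-1}u^i=sz_i$ as in (2.2). Then $z_i=z_1(u^1)^{-1}u^i$, and $z_1$ is tight as $n$ varies. Restriction to $\Omega$ maps $\mathcal W_0$ onto $\mathbb R^\Omega$. So by Claim 1, for any $\varepsilon'>0$ we can choose $k$ and $R$ such that this event has probability at least $1-\varepsilon'$ for all large $n$.

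On this event, round the coordinates of $v$ in that basis. Their joint entropy is at least the sum of the entropies of each coordinate given all the others. The coordinates other than the one along $\ell_i$ determine $X_i$, and are determined by it, up to $O_R(1)$. So the conditional entropy of $X$ is at least $\sum\phi_i-O_R(1)$, where the sum runs over the basis. Averaging gives
$$H(X\mid V,Q)\ge H(X\mid\mathcal Z)\ge(1-\varepsilon')|\Omega|\zeta n-o(n).$$
For small $\varepsilon'$, this contradicts (5.2) and (5.4). Theorems C and B follow. ∎

## 6. Proof of Theorem A

Write $\gamma=k_\gamma e^{\kappa(\gamma)}l_\gamma$ with $k_\gamma,l_\gamma\in\mathrm{SO}(d)$, and put $B_K=B_K(0)$.

**Lemma 6.1.**

(a) *$\mathcal O_R(\gamma)$ is covered by $O_R(1)$ sets of the form $ke^{\kappa(\gamma)}B_1x_0$ with $k\in\mathrm{SO}(d)$.*

(b) *$k_\gamma e^{\kappa(\gamma)}B_Kx_0\subset\mathcal O_R(\gamma)$ for some $R=R(K)$.*

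(c) *If $\mathcal O_R(\gamma)\cap\mathcal O_R(\gamma')\ne\emptyset$ and $|\kappa(\gamma)-\kappa(\gamma')|\le K$, then $\|\gamma^{-1}\gamma'\|=O_{R,K}(1)$.*

*Proof.* Let $\kappa=\kappa(\gamma)$ and $m(k)=e^{-\kappa}k^{-1}\gamma$.

(a) Cover the compact set $\{m\in G:\|m\|\le R\}$ by finitely many small sets. If $m(k)$ and $m(k')$ lie in the same one, then $k'x_0=ke^\kappa m(k)m(k')^{-1}x_0\in ke^\kappa B_1x_0$.

(b) For $b\in B_K$, write the bounded matrix $e^\kappa be^{-\kappa}$ as $k'p$, with $k'\in\mathrm{SO}(d)$ and $p$ upper triangular. Then $m(k_\gamma k')=(e^{-\kappa}pe^\kappa)b^{-1}l_\gamma$ is bounded.

(c) A flag $kx_0$ determines $k$ up to a diagonal sign matrix. So $\gamma^{-1}\gamma'$ is a product of three bounded matrices. ∎

### 6.1. The upper bound

Consider the chart of $\mathcal F_\theta$ given by (2.2) with $S=\Phi_\theta$. In it, the projection of $e^{\kappa(\gamma)}B_1x_0$ lies in a box with sides $O(e^{-\alpha(\kappa(\gamma))})$, $\alpha\in\Phi_\theta$. For $s>0$, cover this box by cubes whose side is its $\lceil s\rceil$-th longest side. By Lemma 6.1(a), the projection of $\mathcal O_R(\gamma)$ has $s$-dimensional Hausdorff content $O_R(e^{-\psi_s(\kappa(\gamma))})$.

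If $s_\theta(\Gamma)<s\le|\Phi_\theta|$, these contents are summable. The set of points lying in infinitely many projected shadows then has content zero. Taking the union over integers $R$ gives $\dim_H\Lambda_\theta^{\rm con}(\Gamma)\le s_\theta(\Gamma)$.

### 6.2. Random walks with large entropy

**Proposition 6.2.** *Let $\Gamma<G$ be discrete and Zariski dense. Let $\varphi$ be a nonnegative combination of roots in $\Phi$ with $\sum_{\gamma\in\Gamma}e^{-\varphi(\kappa(\gamma))}=\infty$. For every $0<q<1$, there is a finitely supported Zariski dense $\mu$ on $\Gamma$ with $h_{\rm RW}\ge q\,\varphi(\lambda)$.*

*Proof.* **Step 1: uniform contraction.** The data $\big(l_\gamma,(\wedge^k\gamma/\|\wedge^k\gamma\|)_{k<d}\big)$ range in a compact space. So there is a point $(l,(\pi_k))$ such that the series still diverges when restricted to the $\gamma$ whose data lie in any given neighbourhood of that point.

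A Zariski dense subgroup contains an element $b$ with distinct positive eigenvalues [BQ, Chapter 6]. Let $b^+$ be its attracting flag. The maps $\wedge^kb^m/\|\wedge^kb^m\|$ converge to a rank one map $\beta_k$, whose image is the Plücker line $b_k^+$.

By Zariski density, choose $f_1,\dots,f_d\in\Gamma$ such that:

- $lf_ib^+\in Nx_0$ and $\pi_kf_ib_k^+\ne0$ for all $i,k$;
- for each $k$, the $d$ numbers $L(lf_ib^+)_{k+1,k}$ are distinct.

Then choose $f_0\in\Gamma$ with $\beta_kf_0\pi_kf_ib^+_k\ne0$ for all $i,k$.

These conditions are open. Choose a small compact neighbourhood $X$ of $b^+$, the set $\Gamma_0\subset\Gamma$ corresponding to a small neighbourhood of $(l,(\pi_k))$, and a large $m$. Then for all $\gamma\in\Gamma_0$ and $1\le i\le d$, the element $g=b^mf_0\gamma f_i$ satisfies
$$gX\subset X,\qquad\|\wedge^kg\,\xi_k\|\asymp\|\wedge^k\gamma\|\quad(\xi\in X),\tag{6.1}$$
where $\xi_k$ is a unit Plücker vector of the $k$-plane of $\xi$.

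Moreover, the sets $l_\gamma f_iX$ lie in a fixed $B_Kx_0$, and their $(k+1,k)$ coordinates are uniformly separated as $i$ varies. By Lemma 6.1(b), $\gamma f_iX\subset\mathcal O_R(\gamma)$ for a fixed $R$.

Let $d_k$ be the distance between the $k$-planes of two flags, and put $\rho_k(\gamma)=e^{\kappa_{k+1}(\gamma)-\kappa_k(\gamma)}$. In the standard chart of the Grassmannian, $e^{\kappa(\gamma)}$ multiplies the $(k+1,k)$ coordinate by $\rho_k(\gamma)$, and the other coordinates by at most this factor. So there are constants $c,C>0$ with the following property. For the distance $d_k$, the $c\rho_k(\gamma)$-neighbourhoods of the $d$ sets $\gamma f_iX$ are pairwise disjoint, and they lie in the ball $\mathcal B_k(\gamma)$ of radius $C\rho_k(\gamma)$ about $\xi_\gamma=\gamma f_1b^+$.

**Step 2: selecting disjoint images.** Let $\Sigma\subset\Gamma_0$ be finite. For $\gamma\in\Sigma$ put
$$n_k(\gamma)=\#\{\gamma'\in\Sigma:\xi_{\gamma'}\in\mathcal B_k(\gamma)\}\in[1,|\Sigma|].$$
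For each $k$, at most one of the $d$ neighbourhoods contains more than half of these points, counted with multiplicity. There are only $d-1$ values of $k$. So some index $i(\gamma)$ has a neighbourhood containing at most half of the points, for every $k$. Put $X_\gamma=\gamma f_{i(\gamma)}X$.

Pass to a subset of $\Sigma$ on which each $\lfloor\log_2n_k\rfloor$ is constant, without changing the counts $n_k$. This loses a factor of at most $(1+\log_2|\Sigma|)^{d-1}$.

Suppose $X_\gamma$ meets $X_{\gamma'}$, with $\gamma,\gamma'$ in this subset. If $2C\rho_k(\gamma')<c\rho_k(\gamma)$, then $\mathcal B_k(\gamma')$ lies in the $c\rho_k(\gamma)$-neighbourhood of $X_\gamma$. That would give $n_k(\gamma')\le n_k(\gamma)/2$, which is impossible. By symmetry, $\kappa(\gamma)-\kappa(\gamma')=O(1)$.

By Lemma 6.1(c) and discreteness, each $X_\gamma$ therefore meets only boundedly many others in the subset. So there is $\Sigma'\subset\Sigma$ with
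$$\log|\Sigma'|\ge\log|\Sigma|-O\big(\log\log(3|\Sigma|)\big)-O(1)\tag{6.2}$$
such that the elements $g_\gamma=b^mf_0\gamma f_{i(\gamma)}$, $\gamma\in\Sigma'$, map $X$ to pairwise disjoint subsets of $X$.

**Step 3: the measure.** The semigroup $\{g\in\Gamma:gX\subset X\}$ contains all large powers of $b$. If $g\in\Gamma$ and $gb^+$ lies in the basin of attraction of $b^+$, the semigroup also contains $b^jgb^j$ for large $j$. Its Zariski closure is a group, and hence equals $G$.

Some finite subset $A$ of this semigroup generates a Zariski dense group. Indeed, choose $A$ so that the Zariski closure of $\langle A\rangle$ has maximal dimension. The identity component of that closure is nontrivial and is normalized by the whole semigroup, so it is $G$.

Fix $q'<1$ and $t>0$ with $(1-t)q'>q$. Since the series diverges on $\Gamma_0$, the quantity $e^{-q'\tau}\#\{\gamma\in\Gamma_0:\varphi(\kappa(\gamma))\le\tau\}$ is unbounded in $\tau\ge0$. So there are finite sets $\Sigma\subset\Gamma_0$ and numbers $\tau\ge0$ with $\varphi\circ\kappa\le\tau$ on $\Sigma$, and with $\log|\Sigma|-q'\tau$ arbitrarily large. Put
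$$\mu=(1-t)\,\mathrm{Unif}\{g_\gamma:\gamma\in\Sigma'\}+t\,\mathrm{Unif}(A).$$

Suppose we are given the positions and values of the letters drawn from $A$. Then the product determines the remaining letters, from left to right, because the sets $g_\gamma X$ are disjoint. Hence $h_{\rm RW}\ge(1-t)\log|\Sigma'|$.

By (6.1), $\lambda$ differs by $O(1)$ from $1-t$ times the average of $\kappa$ over $\Sigma'$. Hence $\varphi(\lambda)\le\tau+O(1)$. All implied constants are independent of $\Sigma$. So (6.2) gives $h_{\rm RW}\ge q\varphi(\lambda)$ once $\log|\Sigma|-q'\tau$ is large enough. ∎

### 6.3. The lower bound

Let $0<s<s_\theta(\Gamma)$ and $0<q<1$. The function $\psi_s$ is the minimum of finitely many nonnegative combinations of roots. One of them, say $\varphi\ge\psi_s$, has a divergent series. Take $\mu$ from Proposition 6.2. Since $\Gamma$ is discrete,
$$h_*=h_{\rm RW}\ge q\varphi(\lambda)\ge q\psi_s(\lambda)\ge\psi_{qs}(\lambda).$$
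By Theorem B, $\dim\nu_\theta\ge qs$.

It remains to check that $\nu_\theta$ gives positive mass to the conical limit set. We have $x=w_n(x\circ T^n)$, and $x\circ T^n$ is independent of $w_n$. By (R2), there is $K$ such that, for every $n$, the event $l_{w_n}(x\circ T^n)\in B_Kx_0$ has probability at least $1/2$.

By Lemma 6.1(b), with probability at least $1/2$ we have $x\in\mathcal O_R(w_n)$ for infinitely many $n$. Since $\|w_n\|\to\infty$, this gives $\nu_\theta(\Lambda_\theta^{\rm con}(\Gamma))\ge1/2$. Exact dimensionality now gives $\dim_H\Lambda^{\rm con}_\theta(\Gamma)\ge qs$. Letting $q\to1$ and $s\to s_\theta(\Gamma)$ proves Theorem A. ∎
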